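\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\newcommand\pr{\noindent\textit{Proof} : }
\newcommand\C{\mathbb{C}}
\renewcommand\P{\mathbb{P}}
\newcommand\eps{\varepsilon}
\newcommand\f{\varphi}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{Linear sections of smooth hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $d\geq 3$ and $\eps>0$, and let $X\subset\P^n$ be any smooth complex hypersurface of degree $d$, with $n$ large. We show that a general hypersurface of degree $d$ in $\P^k$ is a linear section of $X$ if $k\leq(1-\eps)(d!\,n)^{1/(d-1)}$, and that the $k$-plane sections of $X$ vary maximally in moduli if $k\geq(1+\eps)(d!\,n)^{1/(d-1)}$. Both bounds are asymptotically optimal.
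\end{abstract}
\maketitle

\section{Introduction}
By the Alexander--Hirschowitz theorem \cite{AH}, a general form of degree $d\geq3$ in $k+1$ variables is, with four exceptions, a sum of $n+1$ powers of linear forms as soon as the count of parameters allows it, that is, when $(k+1)(n+1)\geq\binom{k+d}{d}$. This is a statement about the $k$-plane sections of the Fermat hypersurface in $\P^n$. Now every smooth hypersurface $X\subset\P^n$ of degree $d$ defines a rational map
\[ s_X:\mathbb{G}(k,n)\dashrightarrow\mathscr{M}_{d,k} \]
to the moduli space of smooth hypersurfaces of degree $d$ in $\P^k$. Harris, Mazur and Pandharipande \cite{HMP} asked whether this map has maximal rank. For $d$ fixed and $n$ large, the dimensions of its source and target cross at $k\sim k_0:=(d!\,n)^{1/(d-1)}$. We answer the question on both sides of this value: \emph{given $\eps>0$, for $n$ large and for every smooth $X$, the map $s_X$ is dominant if $k\leq(1-\eps)k_0$, and generically finite if $k\geq(1+\eps)k_0$.}

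Dominance was proved in \cite{HMP} for $n$ extremely large, and by Starr \cite{S} for $n\geq\binom{d+k-1}{k}+k-1$. Starr asked for the optimal bound $n_0(d,k)$, and suggested that it may be the one given by the count of parameters. Our result confirms this asymptotically: $n_0(d,k)\sim k^{d-1}/d!$ as $k\to\infty$. Beauville \cite{B2} treated the hyperplane sections of cubic threefolds, where the two dimensions are equal. Generic finiteness for arbitrary smooth $X$ has been studied in the literature for hyperplane sections \cite{PRT,BP}, and is proved in that case for all $d\geq4$ in \cite{BMMN}. For a general $X$, see \cite{P}.

As in \cite{B2}, the problem is one about the Jacobian ideal, and we use only that it is generated by a regular sequence. We first show that the differential of $s_X$ has almost maximal rank. Otherwise, an amplification argument would make its kernel impossibly large on a locus of small codimension. Dominance follows quickly. Generic finiteness requires a second ingredient, a bound for the linear syzygies of a regular sequence modulo a few forms.

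\section{Proofs}
\subsection{Linear syzygies}
We work over $\C$. We fix $d\geq3$, and put $e:=d-1$ and $N(m):=\binom{m+d-1}{d}$.

Let $V$ be a finite-dimensional vector space and $S:=\Sym V^*$. A \emph{regular system} is a subspace $W\subset S_e$ spanned by a regular sequence; equivalently, its zero locus has codimension $\dim W$. Any subspace of $W$ is again regular. We will use two standard consequences of Krull's theorem.
\begin{itemize}
\item[(R1)] A subspace of $W$ contained in an ideal generated by $r$ forms of positive degree has dimension $\leq r$.
\item[(R2)] If $U\subset V$ is a subspace of codimension $\leq t$, some subspace of codimension $\leq t$ of $W$ restricts isomorphically to a regular system on $U$.
\end{itemize}

To a linear map $A:\Lambda\to V$ we associate
\[ \mu_A:\Hom(\Lambda,W)\to\Sym^d\Lambda^*,\qquad \mu_A(B)(y)=(By)(Ay)\,. \]
Its image is $A^*(S_1W)$. Its kernel $K(A)$ is the space of linear syzygies of $W$ on $\Lambda$. When $A$ is an inclusion we write $K(\Lambda)$, or $K(W,\Lambda)$. We identify the maps $\C^m\to V$ with the elements $(v_1,\ldots,v_m)$ of $V^m$, and denote by $y_1,\ldots,y_m$ the coordinates of $\C^m$. Adding to $S$ variables which do not occur in $W$ changes neither the generic rank of $\mu_A$, nor the codimension in $V^m$ of the loci where this rank drops. So we may take $\dim V$ as large as we like.

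For $\f\in\Hom(V,W)$ we define $G_\f\in S_d$ by $G_\f(x)=(\f x)(x)$. A regular sequence of degree $\geq2$ has no linear syzygy, so $G_\f\neq0$ if $\f\neq0$. For $y\in V$ we have
\begin{equation}\label{der}
(\partial_yG_\f)(x)=(\f y)(x)+\bigl(\partial_y(\f x)\bigr)(x)\,.
\end{equation}
In particular, for subspaces $U\subset V$ and $W_0\subset W$,
\begin{equation}\label{ideal}
\f(U)\subset W_0\ \Longrightarrow\ \f y\equiv\partial_yG_\f \mod (U^\perp,\partial_yW_0)\,.
\end{equation}

\begin{prop}\label{crit}
Let $X\subset\P(V)$ be a smooth hypersurface with equation $F\in S_d$, and let $W$ be the regular system spanned by the partial derivatives of $F$. If $\mu_A$ is surjective (resp.\ injective) for $A$ general in $V^{k+1}$, then $s_X$ is dominant (resp.\ generically finite).
\end{prop}
\pr Identify $V$ with $W$ by $v\mapsto\partial_vF$. Then $\mu_A$ is the differential at $A$ of the map $\Phi:A\mapsto A^*F$. If it is surjective, $\Phi$ is dominant, and so is $s_X$. If it is injective, $\Phi^{-1}(\Phi(A))$ is finite for $A$ general. This set maps onto the fiber of $s_X$ through the image of $A$.\qed

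\subsection{Two lemmas}
The first lemma turns a failure of surjectivity into an identity on the whole of $V$. It adapts to linear systems the argument by which Bik, Draisma and Eggermont \cite{BDE} bound the strength of a form; Taylor expansions are used in a similar way in \cite{CM}. For $A=(v_1,\ldots,v_i)$ and $\beta\in\mathbb{N}^i$ we write $\partial^\beta=\partial_A^\beta:=\partial_{v_1}^{\beta_1}\cdots\partial_{v_i}^{\beta_i}$.

\begin{lem}\label{taylor}
Let $\mathscr{G}$ be a subspace of $S_\delta$, with $\delta\geq2$. Let $Z\subset V^i$ be an irreducible closed subvariety, stable under $\GL_i$, such that $A^*\mathscr{G}\neq\C[y_1,\ldots,y_i]_\delta$ for all $A\in Z$. Let $\sigma$ be the codimension in $V$ of the general nonempty fiber of the projection $Z\to V^{i-1}$. Then for $A$ general in $Z$:

{\rm a)} $y_i^\delta\notin A^*\mathscr{G}$;

{\rm b)} there exist forms $g_\beta\in S_{|\beta|}$, and an ideal $\mathfrak{c}$ generated by at most $\delta\sigma$ forms of degrees between $1$ and $\delta$, such that
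\[ G\equiv\sum_{0<|\beta|<\delta}g_\beta\,\partial^\beta G\mod\mathfrak{c}\qquad\text{for all }G\in\mathscr{G}\text{ with }A^*G=0\,. \]
\end{lem}
\pr The spaces $A^*\mathscr{G}$ form a vector bundle on a dense open subset of $Z$, stable under $\GL_i$. Each of them misses some $\delta$-th power of a linear form, since these powers span $\C[y_1,\ldots,y_i]_\delta$. This gives a).

Hence near a general point $A=(v_1,\ldots,v_i)$ there are regular functions $c_\alpha$ on $Z$, with $c_{(0,\ldots,0,\delta)}=1$, such that
\[ \sum_{|\alpha|=\delta}c_\alpha(A')\,\partial_{A'}^\alpha G=0\qquad\text{for all }G\in\mathscr{G}\,. \]
We apply this to $A'=(v_1,\ldots,v_{i-1},v_i+x)$. By generic smoothness, the condition $A'\in Z$ is defined near $x=0$ by $\sigma$ power series $\psi_1,\ldots,\psi_\sigma$ without constant term. Lift the $c_\alpha$ to power series in $x$, and expand the powers of $\partial_{v_i+x}$. We get
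\[ \delta!\,G(x)+\sum_{0<|\beta|\leq\delta}c'_\beta(x)\,(\partial^\beta G)(x)\in(\psi_1,\ldots,\psi_\sigma)\,, \]
where the power series $c'_\beta$ do not depend on $G$. If $A^*G=0$, the terms with $|\beta|=\delta$ vanish. Taking homogeneous parts of degree $\delta$ gives b), with $\mathfrak{c}$ generated by the parts of degree $\leq\delta$ of the $\psi_l$.\qed

\medskip
The second lemma bounds the linear syzygies of an arbitrary space of quadrics, once a few variables have been removed. The metric in its proof is obtained by the method of Kempf and Ness \cite{KN}.

\begin{lem}\label{quad}
Let $J\subset\Sym^2U^*$ be a space of quadrics, and let $L>0$. There is a subspace $U'\subset U$ of codimension $\leq\dim J/L$ such that, if $J'$ denotes the restriction of $J$ to $U'$, the kernel of the multiplication map $U'^*\otimes J'\to\Sym^3U'^*$ has dimension $\leq6L\dim J$.
\end{lem}
\pr Choose $U'$ so as to maximize $\dim\{Q\in J\mid Q_{|U'}=0\}-L\codim U'$. This number is $\geq0$, so $\codim U'\leq\dim J/L$. Moreover, for independent linear forms $x_1,\ldots,x_a$ on $U'$, maximality gives
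\begin{equation}\label{slope}
\dim\bigl(J'\cap(x_1,\ldots,x_a)\bigr)\leq La\,.
\end{equation}

Fix a positive definite hermitian form $q_0$ on $U'^*$. For a hermitian form $q$ with $0<q\leq q_0$, let $\Delta(q)$ be its determinant relative to $q_0$. Let $\Delta'(q)$ be the determinant of $q\otimes q$ on $J'$, relative to $q_0\otimes q_0$. Take a $q_0$-orthonormal basis $(x_a)$ diagonalizing $q$, with eigenvalues $t_1\leq t_2\leq\cdots\leq1$. The Cauchy--Binet formula gives
\[ \Delta'(q)=\sum_I|p_I|^2\prod_{x_ax_b\in I}t_at_b\,. \]
Here $I$ runs over the sets of $\dim J'$ quadratic monomials, and the $p_I$ are the Pl\"ucker coordinates of $J'$ in the basis of normalized monomials, with $\sum|p_I|^2=1$.

Call $I$ \emph{admissible} if for each $a$ it has at most $La$ elements in $(x_1,\ldots,x_a)$. For such an $I$, Abel summation gives
\[ \prod_{x_ax_b\in I} t_at_b\ \geq\prod_{x_ax_b\in I} t_{\min(a,b)}^2\ \geq\ \Delta(q)^{2L}\,. \]
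Put $J'$ in echelon form with respect to the filtration by the ideals $(x_1,\ldots,x_a)$. By \eqref{slope}, the pivots form an admissible set $I$ with $p_I\neq0$. This holds for every orthonormal basis, and these bases form a compact set. Hence $\Delta'(q)\geq c\,\Delta(q)^{2L}$, with $c>0$ independent of $q$. It follows that $\Delta'/\Delta^{3L}$ attains its minimum at some $q$. From now on we use this metric.

Let $P$ be the orthogonal projector of $U'^*\otimes U'^*$ onto $J'$, and let $\Theta$ be its partial trace over either factor. Thus $\Theta\geq0$ and $\Tr\Theta=\dim J'$. Given a unit vector $x$, multiply $q$ by $t\leq1$ on $\C x$, leaving it unchanged on the orthogonal complement. The derivatives at $t=1$ of $\log\Delta'$ and $\log\Delta$ are $2q(\Theta x,x)$ and $1$. By minimality $2q(\Theta x,x)\leq3L$, hence $\Tr\Theta^2\leq\frac32L\dim J'$.

Now let $s_{ab}$ denote the transpositions of the factors of $(U'^*)^{\otimes3}$, and $P_{ab}$ the projector $P$ acting on the factors $a,b$. A syzygy $\xi\in U'^*\otimes J'$ satisfies $\xi+s_{12}\xi+s_{13}\xi=0$. Since $s_{13}=s_{23}s_{12}s_{23}$, applying $P_{23}$ shows that $\xi$ is an eigenvector of the hermitian operator $P_{23}s_{12}P_{23}$, with eigenvalue $-\frac12$. So the space of syzygies has dimension at most
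\[ 4\Tr\bigl((P_{23}s_{12}P_{23})^2\bigr)=4\Tr(P_{23}P_{13})=4\Tr\Theta^2\leq6L\dim J\,.\qed \]

\subsection{The rank is almost maximal}
In what follows, the symbols $O$ and $o$ refer to the sequence under consideration.

\begin{prop}\label{almost}
Consider a sequence of integers $m\to\infty$ and of regular systems $W$ with $\dim W=O(m^e)$. For $A$ general in $V^m$, the rank of $\mu_A$ is $\min\bigl(m\dim W,N(m)\bigr)-o(m^d)$.
\end{prop}
\pr Suppose not. After passing to a subsequence, there is $\eps>0$ such that the kernel and the cokernel of $\mu_A$ have dimension $\geq\eps m^d$ for all $A\in V^m$. Fix an integer $r\geq3$ such that, with $j:=\lceil m/r\rceil$, we have $N(m)-N(m-2j)<\eps m^d$ for $m$ large. Then
\begin{equation}\label{nons}
\mu_A\text{ is not surjective for any }A\in V^i\text{ with }m-2j\leq i\leq m\,.
\end{equation}
We take $\dim V\geq m^{d+1}$. The general point of a subvariety of codimension $o(m^d)$ in $V^m$ is then injective.

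For a sequence $\kappa=\kappa(m)$, put $D_\kappa:=\{A\in V^m\mid\dim K(A)\geq\kappa\}$. Say that $\kappa$ is \emph{attained} if $D_\kappa$ is nonempty, of codimension $o(m^d)$. Thus $\eps m^d$ is attained. We will prove:
\[ \text{\emph{if $\kappa$ is attained, so is $\tfrac{r}{r-1}\,\kappa-o(m^d)$.}} \]
Since $\dim K(A)\leq m\dim W=O(m^d)$, a fixed number of iterations will give a contradiction.

\smallskip
\noindent\emph{Step 1: an identity.} Let $Z$ be a component of $D_\kappa$ of maximal dimension. It is stable under $\GL_m$, hence under all $m\times m$ matrices, so its image $Z_i$ in $V^i$ is closed. The codimensions in $V$ of the general fibers of the maps $Z_i\to Z_{i-1}$ add up to $\codim Z$. So for some $i$ with $m-2j<i\leq m-j$, this codimension $\sigma$ is at most $\codim Z/j=o(m^e)$.

Let $A_0=(v_1,\ldots,v_i)$ be general in $Z_i$, and put $E:=\{\f\in\Hom(V,W)\mid A_0^*G_\f=0\}$. By \eqref{nons}, Lemma \ref{taylor} applies to $Z_i$ and $\mathscr{G}=S_1W$. Let $h_1,\ldots,h_\rho$ be the generators of $\mathfrak{c}$ together with the $g_\beta$ for $|\beta|<e$. We have $\rho=o(m^e)$, and
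\begin{equation}\label{id}
G_\f=\sum_{|\beta|=e}g_\beta\,\partial^\beta G_\f+\sum_{l=1}^\rho p_l(\f)\,h_l\qquad\text{for }\f\in E\,,
\end{equation}
with forms $p_l(\f)$ which we choose to depend linearly on $\f$. Note that the $\partial^\beta G_\f$ in this formula are linear forms. All the estimates below are uniform in $A_0$.

\smallskip
\noindent\emph{Step 2: reduction to quadrics.} For $z\in V$ and $f\in S$, let $f_z^{[a]}(x)$ be the part of degree $a$ in $x$ of $f(z+x)$. The cone in $V\times V$ with equations $f_z^{[2]}(x)=0$, for $f\in W$, meets the diagonal along the zero locus of $W$. It has therefore codimension $\geq\dim W$. We fix a general point $z$ of a component of $\{h_1=\cdots=h_\rho=0\}$, and drop the index $z$. Then
\begin{equation}\label{polar}
\codim_V\{x\mid f^{[2]}(x)=0\text{ for all }f\in W\}\geq\dim W-\rho\,.
\end{equation}

Let $U$ be the common kernel of the linear forms $h_l^{[1]}$. Let $J$ be spanned by the restrictions to $U$ of the quadrics $f^{[2]}$ $(f\in W)$, $g_\beta^{[2]}$ $(|\beta|=e)$ and $h_l^{[2]}$. We have $\dim J=O(m^e)$. Lemma \ref{quad} with $L=\sqrt m$ provides $U'\subset U$, of codimension $o(m^e)$ in $V$, on which the space of linear syzygies of $J'$ has dimension $o(m^d)$.

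Let $W_0$ be the space of $f\in W$ such that $f^{[2]}$ agrees on $U'$ with a linear combination of the $h_l^{[2]}$. The locus in \eqref{polar} contains a cone defined by $\codim U'+\rho+\dim(W/W_0)$ equations. Therefore
\[ \dim W_0\leq2\rho+\codim U'=o(m^e)\,. \]

Impose on $\f\in E$ the $O(m^e)$ linear conditions $\f z=0$, $(\partial^\beta G_\f)(z)=0$ for $|\beta|=e$, and $p_l(\f)(z)=0$. Evaluate \eqref{id} at $z+x$ with $x\in U'$, and take the terms of degree $3$ in $x$. Since $h_l(z)=h_l^{[1]}(x)=0$, we find that the linear map
\[ \xi_\f:U'\to J',\qquad \xi_\f(x)=(\f x)^{[2]}-\sum_{|\beta|=e}(\partial^\beta G_\f)(x)\,g_\beta^{[2]}-\sum_lp_l(\f)^{[1]}(x)\,h_l^{[2]} \]
satisfies $\xi_\f(x)(x)=0$. In other words, $\xi_\f$ is a linear syzygy of $J'$. Thus $\xi_\f=0$ for $\f$ in a subspace $E'\subset E$ of codimension $o(m^d)$. Consequently,
\begin{equation}\label{pin}
\text{if }\f\in E',\ x\in U'\text{ and }(\partial^\beta G_\f)(x)=0\text{ for all }|\beta|=e,\text{ then }\f x\in W_0\,.
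\end{equation}

\smallskip
\noindent\emph{Step 3: syzygies vanishing on $j$ vectors.} For $A\in V^m$, let $K^0(A)$ be the subspace of $K(A)$ formed by the maps which vanish on the last $j$ basis vectors of $\C^m$.

Suppose that $A=(v_1,\ldots,v_m)\in Z$ is injective, extends $A_0$, and has its last $j$ vectors in $U'$. The space $E_A:=\{\f\mid A^*G_\f=0\}$ is contained in $E$, and maps onto $K(A)$. For $\f\in E_A$, all the linear forms $\partial^\beta G_\f$ with $|\beta|=e$ vanish at $v_1,\ldots,v_m$. So by \eqref{pin}, the elements of $E_A\cap E'$ send the last $j$ vectors into $W_0$. The codimension of $K^0(A)$ in $K(A)$ is thus at most $\dim(E/E')+j\dim W_0\leq\eta$, where $\eta=o(m^d)$ does not depend on $A$. Hence $A$ belongs to the closed cone
\[ \Gamma:=\{A\in V^m\mid\dim K^0(A)\geq\kappa-\eta\}\,. \]

The fiber of $Z$ over $A_0$ is a cone in $V^{m-i}$. Requiring the last $j$ vectors to lie in $U'$ lowers its dimension by at most $j\codim U'=o(m^d)$. By our choice of $\dim V$, discarding the non-injective $A$ does not lower it further. This holds for every general $A_0\in Z_i$, so $\codim\Gamma\leq\codim Z+o(m^d)=o(m^d)$.

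\smallskip
\noindent\emph{Step 4: amplification.} Cover $\{1,\ldots,m\}$ by $r$ subsets with $j$ elements. Permuting the vectors, we obtain for each of these subsets a copy of $\Gamma$. The $r$ copies are cones in a vector space, so their intersection is nonempty, of codimension $\leq r\codim\Gamma=o(m^d)$. For $A$ in this intersection, $K(A)$ contains $r$ subspaces of dimension $\geq\kappa-\eta$ whose intersection is zero. Therefore
\[ \dim K(A)\leq r\bigl(\dim K(A)-\kappa+\eta\bigr)\,, \]
that is, $\dim K(A)\geq\frac r{r-1}(\kappa-\eta)$.\qed

\begin{prop}\label{surj}
Let $\eps>0$. For $m$ large enough, and for every regular system with $\dim W\geq(1+\eps)m^e/d!$, the map $\mu_A$ is surjective for $A$ general in $V^m$.
\end{prop}
\pr Take a sequence of counterexamples with $m\to\infty$. Shrinking $W$, we may assume $\dim W=\lceil(1+\eps)m^e/d!\rceil$. By Lemma \ref{taylor} a), there is a dense open subset $\Omega\subset V^m$ on which $y_m^d$ is not in the image of $\mu_A$.

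Fix $\gamma>0$ with $(1+\gamma)^e<1+\eps$, and put $m':=\lceil(1+\gamma)m\rceil$. Then $m'\dim W\geq N(m')$ for $m$ large. By Proposition \ref{almost}, for $A'=(v_1,\ldots,v_{m'})$ general the image of $\mu_{A'}$ has codimension $o(m^d)$. So it contains a nonzero form $P$ in the variables $y_m,\ldots,y_{m'}$ alone. For general scalars $c_m,\ldots,c_{m'}$ we have $P(c)\neq0$, and $A:=(v_1,\ldots,v_{m-1},\sum c_lv_l)$ lies in $\Omega$. But the image of $\mu_A$ contains $P(c)\,y_m^d$, a contradiction.\qed

\subsection{Syzygies modulo a few forms}
For a subspace $E\subset\Hom(V,W)$ and $z\in V$, we put $Ez:=\{\f z\mid\f\in E\}$. The following remark is classical, and goes back to \cite{F}.

\begin{lem}\label{fl}
Let $Y\subset V$ be a smooth locally closed subvariety on which $\dim Ez$ is constant. If $\f\in E$ vanishes at $z\in Y$, then $\f(T_zY)\subset Ez$.
\end{lem}
\pr The kernels of the evaluation maps form a vector bundle on $Y$. Extend $\f$ to a local section $z'\mapsto\f_{z'}$ of this bundle, and differentiate the relation $\f_{z'}z'=0$.\qed

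\begin{lem}\label{few}
Let $W$ be a regular system, and let $h_1,\ldots,h_{\rho-1}$ be forms of degrees between $2$ and $e$. Let $E$ be the space of $\f\in\Hom(V,W)$ such that $G_\f\in(h_1,\ldots,h_{\rho-1})$. Then $\dim Ey\leq2d\rho$ for all $y\in V$.
\end{lem}
\pr Put $c:=(e-1)\rho+2$. Adding variables and enlarging $W$, we may assume $\dim W=\dim V=\nu>c$. We also adjoin a form $h_\rho\in S_e\smallsetminus W$. These operations can only enlarge $E$.

Let $(f_a)$ be a basis of $W$. Write $\f=\sum\f_a\otimes f_a$ and $G_\f=\sum p_l(\f)h_l$, with $p_l$ linear on $E$. Put $f'_a:=f_a+\sum_lu_{al}h_l$, where the $u_{al}$ are general forms of degree $e-\deg h_l$. Then $(f'_a)$ is a regular sequence whose span does not contain $h_\rho$, since both properties are open and hold for $u=0$. We have
\[ \sum_a\f_af'_a=\sum_lp'_l(\f)h_l\,,\qquad\text{with}\quad p'_l(\f):=p_l(\f)+\sum_a\f_au_{al}\,. \]
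Let $M$ be the cokernel of $p':E\otimes S(-d)\to\bigoplus_lS(-\deg h_l)$. It surjects onto the ideal $(h_1,\ldots,h_\rho)$ of the Gorenstein algebra $S/(f')$. This ideal is nonzero, so it contains the socle. Therefore
\begin{equation}\label{socle}
M/(f')M\text{ is nonzero in degree }\nu(e-1)\,.
\end{equation}

We claim that $\codim\Supp M<c$. Otherwise $\rho+c-1$ general elements of $E$ define a module $M'$, surjecting onto $M$, whose support also has codimension $\geq c$. The maximal minors of its presentation matrix then have the generic codimension $c$. So $M'$ is Cohen--Macaulay, and is resolved by the Buchsbaum--Rim complex \cite[Theorem A2.10]{E}. For a presentation $F_1\to F_0$, the last term of this complex is $\det F_1\otimes\det F_0^*\otimes\Sym^{c-2}F_0^*$. Since $\deg h_l\geq2$, it is generated in degrees $\leq d(\rho+c-1)-2\rho-2(c-2)$.

Now $\nu-c$ general linear combinations of the $f'_a$ form a regular sequence on $M'$, with a quotient of finite length. This quotient is resolved by the tensor product of the above complex with a Koszul complex, so its top degree is at most
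\[ d(\rho+c-1)-2\rho-2(c-2)+(\nu-c)e-\nu=\nu(e-1)+1-e\,. \]
This contradicts \eqref{socle}, and proves the claim.

Let $Y_r:=\{z\in V\smallsetminus0\mid\dim Ez=r\}$. A point $z\in Y_r$ lies in $\Supp M$ if and only if there exists $\lambda\in\P^{\rho-1}$ with $\sum_l\lambda_l\,p'_l(\f)(z)=0$ for all $\f\in E$. For $z$ and $\lambda$ fixed, the vector $(\sum_l\lambda_lu_{al}(z))_a$ takes all values in $\C^\nu$ as $u$ varies, so this condition on $u$ has codimension $\geq r$. Hence for $u$ general,
\[ \codim(Y_r\cap\Supp M)\geq\codim Y_r+r-(\rho-1)\,. \]
By the claim, there is an $r$ with $\codim Y_r+r\leq c+\rho-2=e\rho$. (In the language of \cite{KMZ}, $E$ has geometric rank $\leq e\rho$.)

Let $z$ be a general point of a largest component of $Y_r$, and $U:=T_zY_r$. Let $\f\in E$ vanish at $z$. By Lemma \ref{fl} we have $\f(U)\subset Ez$. So by \eqref{ideal}, $\f y$ belongs to the ideal generated by the $h_l$, the $\partial_yh_l$, $U^\perp$ and $\partial_y(Ez)$. This ideal has at most $(e+2)\rho$ generators, all of positive degree. By (R1), $\dim Ey\leq r+(e+2)\rho\leq2d\rho$.\qed

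\subsection{Injectivity}
Let $\tau(w)$ be the least $m\geq1$ such that, for every regular system $W$ of dimension $\leq w$, we have $K(W,\Lambda)=0$ for a general subspace $\Lambda$ of dimension $m$. It is finite, because $W$ remains regular on a general subspace of dimension $w$.

For a subspace $H\subset V$, let $W_H$ be the space of elements of $W$ vanishing on $H$. It follows from \eqref{der} that for $H\subset\Lambda$, the kernel of the restriction map $K(\Lambda)\to K(H)$ is contained in $K(W_H,\Lambda)$. Also $\Hom(H,W_H)\subset K(H)$. This has two consequences.
\begin{itemize}
\item[(K1)] If $H\neq0$ and $K(H)=0$, then $W_H=0$, and $K(\Lambda)=0$ for all $\Lambda\supset H$.
\item[(K2)] Let $\Lambda\supset H$. Suppose that $W_H=0$, or that $\Lambda$ contains $\tau(\dim W_H)$ general vectors. Then $W_\Lambda=0$, and $K(\Lambda)\to K(H)$ is injective.
\end{itemize}
Here and below, ``general'' means general with respect to all the previous choices.

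Suppose $W_\Lambda=0$, and choose a left inverse $\pi:\Sym^e\Lambda^*\to W$ of the restriction map. For $B\in K(\Lambda)$ we define $\f_B\in\Hom(V,W)$ by
\[ \f_B(v):=-\pi\bigl(x\mapsto(\partial_v(Bx))(x)\bigr)\,. \]
By \eqref{der}, any syzygy on a subspace containing $\Lambda$ which extends $B$ is a restriction of $\f_B$. Let $E(\Lambda)$ be the space formed by the $\f_B$; it is isomorphic to $K(\Lambda)$.

\begin{lem}\label{struct}
Assume $W_\Lambda=0$ and $\kappa:=\dim K(\Lambda)>0$. Let $t=O(\kappa^{1/d})$ be the least integer with $N(t)>\kappa$. Let $\Lambda'$ be a general subspace of dimension $t$, and $E_1:=\{\f\in E(\Lambda)\mid G_{\f|\Lambda'}=0\}$. There exist subspaces
\[ U\subset V\text{ of codimension }\leq t,\qquad W_0\subset W\text{ of dimension }O(t^e),\qquad E_2\subset E_1\text{ of codimension }O(t^e), \]
such that $\f(U)\subset W_0$ for all $\f\in E_2$. The implied constants depend only on $d$.
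\end{lem}
\pr Since $\kappa<N(t)$, Lemma \ref{taylor} applies to $Z=V^t$ and $\mathscr{G}=\{G_\f\mid\f\in E(\Lambda)\}$, with $\sigma=0$. So for $\f\in E_1$, the form $G_\f$ lies in the ideal generated by the $g_\beta$. There are $O(t^e)$ of these, and $t$ of them are linear. Let $U$ be the common kernel of the linear ones.

By (R2) we have $W=W'\oplus W''$, with $W'$ regular on $U$ and $\dim W''\leq t$. Apply Lemma \ref{few} on $U$ to the system $W'$, taking for the $h_l$ the nonlinear $g_\beta$ and a basis of $W''$. We get $\dim E_1z=O(t^e)$ for all $z\in U$. Take $z$ general in $U$, and put $W_0:=E_1z$ and $E_2:=\{\f\in E_1\mid\f z=0\}$. We conclude by Lemma \ref{fl}.\qed

\begin{prop}\label{inj}
We have $\limsup\limits_{w\to\infty}\tau(w)/w^{1/e}\leq(d!)^{1/e}$.
\end{prop}
\pr Suppose that this upper limit $\lambda$, which may be infinite, is $>(d!)^{1/e}$. Choose a sequence $w\to\infty$ along which $T:=\tau(w)$ satisfies $T/w^{1/e}\to\lambda$, and such that
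\begin{equation}\label{small}
b=o(w)\ \Longrightarrow\ \tau(b)=o(T)\,.
\end{equation}
This is automatic if $\lambda<\infty$. If $\lambda=\infty$, take the values of $w$ at which $\tau(w)/w^{1/e}$ reaches a new maximum.

For each $w$, let $W$ be a regular system of dimension $\leq w$ with a nonzero syzygy on the general subspace of dimension $T-1$. Put $m:=\lceil(d!\,w)^{1/e}\rceil$; then $\lim m/T<1$. We start from a general subspace $\Lambda_0$ of dimension $m$, and show that the syzygies disappear after adding $o(T)$ general vectors. By (K1) this will be a contradiction. We may assume that the spaces of syzygies met on the way are nonzero.

Since $N(m)\geq mw$, Proposition \ref{almost} gives $\dim K(\Lambda_0)=o(m^d)$. Hence $\dim W_{\Lambda_0}\leq\dim K(\Lambda_0)/m=o(w)$. By (K2) and \eqref{small}, after adding $o(T)$ vectors we get a subspace $\Lambda$ with $W_\Lambda=0$ and $\dim K(\Lambda)=o(m^d)$. From now on, enlarging the subspace cannot increase the dimension of $K$.

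\smallskip
\noindent\emph{Step 1: we reach $\dim K=o(T^e)$.} Apply Lemma \ref{struct} to $\Lambda$; we have $t=o(m)$ and $\dim W_0=o(w)$. Let $\Lambda_1$ be spanned by $\Lambda$, $\Lambda'$ and $t+\tau(\dim W_0)=o(T)$ general vectors, and put $H:=\Lambda_1\cap U$.

The space $H$ contains a general subspace of $U$ of dimension $\tau(\dim W_0)$. By (R2) and (K1), a subspace of codimension $\leq t$ of $W_0$ has no syzygy on $H$, so $\dim K(W_0,H)\leq t\dim H$. Every element of $K(\Lambda_1)$ is the restriction of an element of $E_1$. Therefore the rank of $K(\Lambda_1)\to K(H)$ is at most
\[ O(t^e)+t\dim H=o(T^e)\,, \]
where we use $e\geq2$. On the other hand $H\cap\Lambda_0$ has codimension $\leq t$ in $\Lambda_0$, so
\[ \dim W_H\leq\dim W_{\Lambda_0}+t\,m^{e-1}=o(w)\,. \]
By (K2) and \eqref{small}, after adding $o(T)$ vectors to $\Lambda_1$ the restriction of syzygies to $H$ becomes injective. It factors through $K(\Lambda_1)$, so we now have $\dim K=o(T^e)$.

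\smallskip
\noindent\emph{Step 2: we pass from $\kappa$ to $O(\kappa^{e/d})$.} Let $\Lambda$ denote the subspace obtained so far. The number $\kappa:=\dim K(\Lambda)$ is both $o(T^e)$ and $o(m^d)$. Apply Lemma \ref{struct} to $\Lambda$, then choose a general vector $y$. Let $t'=O(\kappa^{1/e})=o(T)$ be the least integer with $\dim\Sym^e\C^{t'}>\kappa$. Let $\Lambda''$ be general of dimension $t'$, and put $\Lambda_1:=\Lambda+\Lambda'+\C y+\Lambda''$.

Apply Lemma \ref{taylor}, in degree $e$, to $Z=V^{t'}$ and $\mathscr{G}=\{\partial_yG_\f\mid\f\in E(\Lambda)\}$. It shows that the elements of $\mathscr{G}$ vanishing on $\Lambda''$ lie in a fixed ideal $\mathfrak{b}$, generated by $O(t'^{\,e-1})$ forms of positive degree. If $\f\in E_2$ and $G_\f$ vanishes on $\Lambda_1$, then \eqref{ideal} gives $\f y\in\mathfrak{b}+(U^\perp,\partial_yW_0)$. By (R1), the space $W_1:=K(\Lambda_1)y$ satisfies
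\[ \dim W_1=O(t^e+t'^{\,e-1})=O(\kappa^{e/d})=o(w)\,. \]

Let $\Lambda_2$ be spanned by $\Lambda_1$ and $\tau(\dim W_1)=o(T)$ general vectors, so that $K(W_1,\Lambda_2)=0$. The space $\Lambda_2$ has been built from successive general vectors, one of which is $y$. Thus the pair $(\Lambda_2,y)$ is general, and the function $z\mapsto\dim K(\Lambda_2)z$ on $\Lambda_2$ is maximal at $y$. By Lemma \ref{fl}, an element of $K(\Lambda_2)$ vanishing at $y$ takes its values in $K(\Lambda_2)y\subset W_1$, hence is zero. Therefore $\dim K(\Lambda_2)\leq\dim W_1=O(\kappa^{e/d})$.

\smallskip
\noindent\emph{Step 3: conclusion.} Repeat Step 2 a fixed number $s$ of times, with $d(e/d)^s\leq1$. We obtain a subspace $\Lambda$ of dimension $m+o(T)$ with $\dim K(\Lambda)=o(m)$. As long as $K(\Lambda)\neq0$, adding one general vector $v$ lowers its dimension. Indeed for $B\neq0$ in $K(\Lambda)$ we have $G_{\f_B}\neq0$, hence $G_{\f_B}(v)\neq0$, and $B$ does not extend to $\Lambda+\C v$. So $o(m)$ further vectors make $K$ vanish.\qed

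\subsection{The theorem}

\begin{thm}
Let $d\geq3$ and $\eps>0$. There exists $n_1=n_1(d,\eps)$ such that the following holds for all $n\geq n_1$, all smooth hypersurfaces $X\subset\P^n$ of degree $d$, and all $k$ with $1\leq k\leq n-1$.

{\rm a)} If $k\leq(1-\eps)(d!\,n)^{1/(d-1)}$, the map $s_X:\mathbb{G}(k,n)\dashrightarrow\mathscr{M}_{d,k}$ is dominant.

{\rm b)} If $k\geq(1+\eps)(d!\,n)^{1/(d-1)}$, it is generically finite onto its image.
\end{thm}
\pr We may assume $\eps<1$. We use Proposition \ref{crit}, with $\dim W=n+1$. For $n$ large, Proposition \ref{surj} shows that $\mu_A$ is surjective for $A$ general in $V^m$, where $m=\lfloor(1-\eps)(d!\,n)^{1/e}\rfloor+1$. By restriction the same holds for all smaller $m$, which gives a). In case b), Proposition \ref{inj} gives $k+1\geq\tau(n+1)$ for $n$ large. So $\mu_A$ is injective for $A$ general in $V^{k+1}$, by (K1).\qed

\medskip
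\noindent\emph{Remarks}$.-\ 1)$ Part a) extends to singular hypersurfaces. Let $F$ be any form of degree $d$ whose singular locus has codimension $c$ in $V$. Its partial derivatives span a space containing a regular system of dimension $c$. By Proposition \ref{surj}, if $m$ is large and $c\geq(1+\eps)m^{d-1}/d!$, a general form of degree $d$ in $m$ variables is obtained from $F$ by a linear substitution. The count of parameters for a smooth $F$ shows that the constant $1/d!$ cannot be lowered.

\smallskip
2) Part b) is a strong form of the weak Lefschetz property considered in \cite{B2}. Let $\mathfrak{J}$ be the Jacobian ring of $X$, or any artinian complete intersection of $n+1$ forms of degree $d-1$. For $k$ as in b), let $\ell_1,\ldots,\ell_{n-k}$ be general linear forms. Proposition \ref{inj} determines the dimension of each quotient $\mathfrak{J}/(\ell_1,\ldots,\ell_i)$ in degrees $d-1$ and $d$. It follows that each $\ell_i$ acts injectively on $\mathfrak{J}/(\ell_1,\ldots,\ell_{i-1})$ from degree $d-1$ to degree $d$. This includes, for $n$ large, the case $d=3$, which is not covered by \cite{BMMN}.

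\smallskip
3) The Theorem is asymptotic. It says nothing for small $n$, and it leaves undecided $o(k_0)$ values of $k$ around $k_0$. An exact statement would have to allow exceptions. For instance, the plane sections of the Fermat quartic threefold are Clebsch quartics, so they are not general, although $\mathbb{G}(2,4)$ and $\mathscr{M}_{4,2}$ both have dimension $6$.

\smallskip
4) Characteristic zero is essential. In characteristic $p$, the smooth hyperplane sections of the Fermat hypersurface of degree $p+1$ are all isomorphic, in every dimension \cite{B1}.

\end{document}
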